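\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\def\sE{{\mathcal E}} \def\sF{{\mathcal F}} \def\sB{{\mathcal B}} \def\sC{{\mathcal C}}
\def\bR{{\mathbb R}} \def\eps{\varepsilon} \def\ol{\overline}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}
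\newcommand{\PHI}{\operatorname{PHI}}

\begin{document}
\title{Anomalous parabolic Harnack inequality is possible exactly in the absence of ruled tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the doubling and reverse doubling metric measure spaces on which some symmetric Markov process satisfies the parabolic Harnack inequality with space-time scaling $r^\beta$ for some $\beta>2$. Such a process exists if and only if no weak tangent of the space is ruled by geodesic lines, and it can then be chosen to be stable-like. If the inequality holds with $\beta=2$, then either it holds for another process with $\beta>2$, or some weak tangent supports a Poincar\'e inequality. For measures on Euclidean space the criterion is explicit and gives a lower bound of sharp order on the attainable exponents. The proofs rest on a multiscale construction of cutoff functions and on the existence of a jump kernel under the parabolic Harnack inequality.
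\end{abstract}

\section{Introduction}
The parabolic Harnack inequality comes with an exponent $\beta$, which records that the process needs time $r^\beta$ to travel a distance $r$. For Brownian motion on $\bR^N$ we have $\beta=2$, and for stable processes $\beta<2$. The anomalous range $\beta>2$ is typical of fractals.

For a \emph{given} process the inequality is well understood. It was characterized by Grigor'yan \cite{Gri} and Saloff-Coste \cite{Sal} on manifolds, in \cite{BBK,GHL} for anomalous diffusions, and by Chen, Kumagai and Wang \cite{CKW2,CKW3} for processes with jumps. Liu and Murugan \cite{LM} removed an a priori hypothesis from the last characterization by showing that the inequality forces the jumping measure to have a density. Much of this theory was developed in order to reach $\beta\ge 2$, but it does not say on which \emph{spaces} such exponents occur. Stable-like processes of index $\beta<2$ exist on every space considered below \cite{CK,CKW1}. For $\beta\ge2$, their existence has been reduced to that of good cutoff functions \cite{CKW1,GHH,CGHL}, and most recently to a capacity upper bound \cite{Mur}.

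Here we answer the existence question for $\beta>2$ in geometric terms. The only obstruction is that, along some sequence of locations and scales, the measure looks like a superposition of straight lines.

\subsection{Framework and results}
Throughout, $(M,d)$ is a complete, unbounded metric space and $\mu$ is a Borel measure on $M$ which is positive and finite on balls. We write $B(x,r)$ and $\ol B(x,r)$ for open and closed balls, and $V(x,r)=\mu(B(x,r))$. Our standing hypotheses are \emph{volume doubling} and \emph{reverse volume doubling}: for some $C_D,A_D>1$,
\begin{equation}\label{VD}
V(x,2r)\le C_DV(x,r),\qquad V(x,A_Dr)\ge 2V(x,r)\qquad\text{for all }x\in M,\ r>0.
\end{equation}
In particular, closed balls are compact. No connectedness is assumed.

By a \emph{Dirichlet form} we mean a regular symmetric Dirichlet form $(\sE,\sF)$ on $L^2(M,\mu)$ without killing. Thus
\[
\sE(f):=\sE(f,f)=\Gamma_c(f)(M)+\int_{M\times M\setminus\diag}(f(x)-f(y))^2\,J(dx,dy),
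\]
where $\Gamma_c(f)$ is the energy measure of the strongly local part and $J$ is the jumping measure. Either part may vanish. Let $X$ be the associated Hunt process.

\begin{definition}
A nearly Borel function $u$ on $[0,\infty)\times M$ is \emph{caloric} in an open cylinder $Q$ if the following holds for $x$ outside a properly exceptional set. Whenever $U\Subset Q$ is open and $(t,x)\in U$, we have $u(t,x)=\mathbb E^x[u(t-\tau,X_\tau)]$, where $\tau$ is the exit time of $s\mapsto(t-s,X_s)$ from $U$.

The form satisfies $\PHI(\beta)$ if there are $c_0\in(0,1)$, $0<C_1<C_2<C_3<C_4$ and $C_5>1$ such that
\[
\esssup_{(t+C_1r^\beta,\,t+C_2r^\beta)\times B(x,c_0r)}u\le C_5\essinf_{(t+C_3r^\beta,\,t+C_4r^\beta)\times B(x,c_0r)}u
\]
for all $x\in M$, $t\ge0$, $r>0$ and all $u\ge0$ caloric in $(t,t+C_4r^\beta)\times B(x,r)$. We put
\[
\sB(M)=\{\beta>0:\text{ some Dirichlet form on }L^2(M,\mu)\text{ satisfies }\PHI(\beta)\}.
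\]
The process is \emph{stable-like of index $\beta$} if $\Gamma_c=0$, $J=j\cdot(\mu\otimes\mu)$, and there is a heat kernel $p_t$, with
\begin{equation}\label{e:stable}
j(x,y)\asymp\frac1{V(x,d(x,y))\,d(x,y)^\beta},\qquad p_t(x,y)\asymp\frac1{V(x,t^{1/\beta})}\wedge t\,j(x,y).
\end{equation}
\end{definition}

A stable-like process of index $\beta$ satisfies $\PHI(\beta)$ \cite[Corollary 1.21]{CKW2}. Hence $(0,2)\subset\sB(M)$.

\begin{definition}
A \emph{rescaling} of $M$ is a pointed space $(M,d/r,c\mu,x)$ with $x\in M$ and $r,c>0$. A \emph{weak tangent} is a pointed measured Gromov--Hausdorff limit $(Y,d,\nu,o)$, with $\nu\ne0$, of a sequence of rescalings. It is a \emph{tangent at $x$} if all the base points equal $x$ and $r\to0$.
\end{definition}

\begin{definition}
Let $\sC(Y)$ be the space of $1$-Lipschitz curves $\gamma:\bR\to Y$, with locally uniform convergence. Put $e(\gamma)=\gamma(0)$ and $\theta_t\gamma=\gamma(t+\cdot)$. A \emph{line} is an isometric embedding of $\bR$. We call $(Y,d,\nu)$ \emph{ruled} if $\nu=e_*\Pi$ for a measure $\Pi$ on $\sC(Y)$ that is concentrated on lines and invariant under all the shifts $\theta_t$.
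\end{definition}

For example, the product of $\bR$ with any metric measure space is ruled. Our main result is the following.

\begin{theorem}\label{t:main}
Let $(M,d,\mu)$ be complete and unbounded and satisfy \eqref{VD}. The following are equivalent.
\begin{enumerate}[(i)]
\item Some Dirichlet form on $L^2(M,\mu)$ satisfies $\PHI(\beta)$ with $\beta>2$.
\item $M$ carries a stable-like process of index $2$.
\item There is $\beta_0>2$ such that $M$ carries a stable-like process of every index $\beta\in(0,\beta_0)$.
\item No weak tangent of $M$ is ruled.
\end{enumerate}
\end{theorem}

If (iv) fails, then $\sB(M)$ is $(0,2)$ or $(0,2]$. The next theorem shows that the second case is rigid. Let $L_sf(x)$ be the Lipschitz constant of $f$ on $B(x,s)$, and let $\lip f=\lim_{s\downarrow0}L_sf$. A doubling space $(Y,d,\nu)$ is a \emph{PI space} if there are $C,A\ge 1$ such that, for all balls and all Lipschitz $f$,
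\[
\int_{B(y,R)}|f-f_{B(y,R)}|^2\,d\nu\le CR^2\int_{B(y,AR)}(\lip f)^2\,d\nu .
\]

\begin{theorem}\label{t:two}
In the setting of Theorem \ref{t:main}, suppose that $2\in\sB(M)$, and let $(Y,d,\nu)$ be a ruled weak tangent of $M$. Then for $\nu$-almost every $y$, all tangents of $Y$ at $y$ are PI spaces. Consequently, if no weak tangent of $M$ is a PI space, then either $\sB(M)=(0,2)$ or $\sB(M)\supset(0,\beta_0)$ for some $\beta_0>2$.
\end{theorem}

Now let $M\subset\bR^N$ have the Euclidean metric. A \emph{blow-up} of $\mu$ is a non-zero vague limit of measures $c_n\mu(x_n+r_n\,\cdot)$ with $x_n\in M$ and arbitrary $r_n,c_n>0$. We measure the failure of translation invariance by
\[
\eps(\mu)=\inf_{x\in M,\ r>0,\ |v|=1}\ \sup_\psi\ \frac1{V(x,r)}\int v\cdot\nabla\psi\,d\mu\in[0,1],
\]
where $\psi\in C_c^\infty(\bR^N)$ is supported in $\{|\cdot-x|<r\}$ and $|\nabla^2\psi|\le1/r$ in operator norm.

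\begin{theorem}\label{t:euclid}
In the setting of Theorem \ref{t:main}, let $M\subset\bR^N$.
\begin{enumerate}[(a)]
\item Conditions (i)--(iv) hold if and only if $\eps(\mu)>0$, and if and only if no blow-up of $\mu$ is invariant under the translations along a line.
\item If $\eps(\mu)>0$, then (iii) holds with $\beta_0=2+c\,\eps(\mu)^2$, where $c>0$ depends only on $C_D$.
\item If $\eps(\mu)=0$ and $2\in\sB(M)$, then Lebesgue measure on some linear subspace is a blow-up of $\mu$.
\end{enumerate}
\end{theorem}

The power $2$ in (b) is optimal (Example \ref{x:sharp}). For the sets considered by Chen and Kumagai \cite{CK}, the criterion does not involve the measure.

\begin{cor}\label{c:dset}
Let $M\subset\bR^N$ be closed and unbounded, with $V(x,r)\asymp r^\alpha$ for some $\alpha>0$. Then (i)--(iv) hold if and only if there is $c>0$ such that
\begin{equation}\label{NC}
\sup_{y\in M\cap B(x,r),\ |t|\le r}\dist(y+tv,M)\ge cr\qquad\text{for all }x\in M,\ r>0,\ |v|=1.
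\end{equation}
If \eqref{NC} fails and $\alpha$ is not an integer, then $\sB(M)=(0,2)$.
\end{cor}

\begin{remark}
\begin{enumerate}[(a)]
\item Cao, Grigor'yan, Hu and Liu \cite{CGHL} study the supremum $\beta^\sharp$ of the indices of stable-like processes on a space. Theorem \ref{t:main} determines when $\beta^\sharp>2$.
\item The closest earlier result is due to A.~Chen \cite{Chen}. For a space that is assumed to carry a diffusion with sub-Gaussian bounds, it shows that the walk dimension exceeds $2$ exactly when the modulus of curves vanishes; see also \cite[Theorem 4.1]{EM}. In Theorem \ref{t:main} no process is given in advance, and there need not be any diffusion. The implication (iv)$\Rightarrow$(iii) is in the spirit of Keith and Laakso \cite{KL}, who lower the dimension of an Ahlfors regular space when its weak tangents have vanishing modulus.
\item Condition \eqref{NC} holds if every ball of radius $r$ centered on $M$ contains a component of $\bR^N\setminus M$ of inradius comparable to $r$. Indeed, every line through such a hole meets $M$. This covers unbounded planar Sierpi\'nski carpets with no symmetry assumption.
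\item Let $K\subset\bR$ be the unbounded middle-thirds Cantor set. By Corollary \ref{c:dset}, $K$ carries a stable-like process of index $2$, whereas $\sB(\bR\times K)=(0,2)$. The product of this process with Brownian motion has $p_t(x,y)\asymp1/V(x,\sqrt t)$ for $|x-y|\le\sqrt t$, but its jumping measure is singular. So the existence of a jump kernel is essential to Theorem \ref{t:two}.
\item We do not compute $\sup\sB(M)$ when it exceeds $2$. Nor do we decide whether $2\in\sB(M)$ for a general space with a PI weak tangent.
\end{enumerate}
\end{remark}

To construct the processes, we show that a sufficiently large gain in the energy of Lipschitz cutoff functions can be iterated through the scales to give a gain of a power. If there is no such gain, a limit space has many curves, and a second limit straightens them into lines. Conversely, a function of finite energy is differentiable along the lines of a ruled tangent. This excludes $\beta>2$. For $\beta=2$ it spreads out the values of the function in small balls, and the upper bound on the jump kernel then forces the jumps to disappear at small scales. This last step is analogous to Brezis's criterion for constant functions \cite{Bre}.

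\begin{notation}
\begin{enumerate}[(a)]
\item We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the points, scales and functions involved, and $a\asymp b$ if $a\lesssim b\lesssim a$. The mean of $f$ over $B$ is $f_B$.
\item A \emph{cutoff} for $B(x,r)$ is a Borel function $\psi$ with $\one_{B(x,r)}\le\psi\le\one_{B(x,2r)}$.
\item We put $D(x,R,s)=\{(y,z)\in\ol B(x,R)^2:d(y,z)\ge s\}$ and
\[
K_s(f)=\int\frac1{V(y,s)}\int_{B(y,s)}(f(y)-f(z))^2\,\mu(dz)\,\mu(dy).
\]
\end{enumerate}
\end{notation}

\section{Proofs}
The known results that we use are collected in \S\ref{s:fi} and \S\ref{s:wt}. We construct stable-like processes in \S\ref{s:exist}, and complete the proofs of Theorems \ref{t:main} and \ref{t:two} in \S\ref{s:obs}. Euclidean measures are treated in \S\ref{s:euc}.

\subsection{Functional inequalities}\label{s:fi}

\begin{prop}\label{p:known}
\begin{enumerate}[(a)]
\item If a Dirichlet form satisfies $\PHI(\beta)$ with $\beta\ge2$, then there is $A\ge1$ such that, for all $B=B(x,r)$, $B^*=B(x,Ar)$ and bounded $f\in\sF$,
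\begin{gather}
\int_B|f-f_B|^2\,d\mu\lesssim r^\beta\Big(\Gamma_c(f)(B^*)+\int_{B^*\times B^*}(f(y)-f(z))^2\,J(dy,dz)\Big),\label{PI}\\
\text{there is a cutoff $\psi\in\sF$ for $B$ with }\sE(\psi)\lesssim V(x,r)/r^\beta,\label{Cap}\\
J(dy,dz)\lesssim\frac{\mu(dy)\,\mu(dz)}{V(y,d(y,z))\,d(y,z)^\beta}.\label{J}
\end{gather}
\item Let $\beta>0$. If a pure jump Dirichlet form has a jump kernel $j$ as in \eqref{e:stable} and satisfies \eqref{Cap}, then its process is stable-like of index $\beta$.
\end{enumerate}
\end{prop}

Part (a) is contained in \cite[Theorem 1.20]{CKW2} for pure jump forms, in \cite[Theorem 1.18]{CKW3} when both parts are present, and in \cite{BGK,GHL} for strongly local forms. The bound \eqref{Cap} follows from the cutoff Sobolev inequality in those results. By \cite[Theorem 1.2 and Remark 1.3]{LM}, no a priori assumption on $J$ is needed. Part (b) is \cite[Theorem 1.7]{Mur}.

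An \emph{$s$-net} is a maximal $s$-separated set $\{z_1,z_2,\dots\}$. For each $a>0$, the balls $B(z_i,as)$ have overlap bounded in terms of $a$ and $C_D$. Summing \eqref{PI} over the balls $B(z_i,2s)$ gives
\begin{equation}\label{e:KS}
K_s(f)\lesssim s^\beta\sE(f)\qquad\text{for all $s>0$ and bounded $f\in\sF$.}
\end{equation}
Given cutoffs $\psi_i$ for $B(z_i,s)$, write $j\sim i$ if $d(z_i,z_j)<4s$, and define
\begin{equation}\label{e:T}
\chi_i=\psi_i\prod_{j<i}(1-\psi_j)=\psi_i\prod_{j<i,\ j\sim i}(1-\psi_j),\qquad Tf=\sum_if(z_i)\chi_i .
\end{equation}
Then $\sum_i\chi_i=1$ and $0\le\chi_i\le\one_{B(z_i,2s)}$. Hence
\begin{equation}\label{e:Tf}
|Tf(y)-f(y)|\le\sup_{B(y,2s)}|f-f(y)|\le 2s\,L_{2s}f(y).
\end{equation}

\subsection{Weak tangents and curves}\label{s:wt}
All the spaces below are complete and doubling. We recall some standard facts on convergence of spaces with a common doubling constant; see \cite[Chapter 11]{HKST} and \cite{GMS}.

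We have $(Y_n,d,\nu_n,o_n)\to(Y,d,\nu,o)$ if and only if the spaces embed isometrically in one proper space $Z$ so that $o_n\to o$ and $\nu_n\to\nu$ vaguely. In that case $Y_n\to Y$ in the local Hausdorff sense, and $\nu$ is doubling with the same constant. We always work in such a space $Z$. Every sequence with $\nu_n(B(o_n,1))=1$ has a convergent subsequence. The convergence is metrizable, so a weak tangent of a weak tangent of $M$ is a weak tangent of $M$.

We use two semicontinuity properties. First, if $f$ is Lipschitz on $Z$ and $K\subset Z$ is compact, then
\begin{equation}\label{e:usc}
\lim_{s\downarrow0}\limsup_{n\to\infty}\int_K(L_sf)^2\,d\nu_n\le\int_K(\lip f)^2\,d\nu,
\end{equation}
with Lipschitz constants computed in $Z$. This holds because the upper semicontinuous envelope of $L_sf$ is at most $L_{2s}f$. Second, let $h_n,h\ge0$ satisfy $h(y)\le\liminf h_n(y_n)$ whenever $Y_n\ni y_n\to y$. Then Fatou's lemma for varying measures \cite{Ser} gives
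\begin{equation}\label{e:fatou}
\int h\,d\nu\le\liminf_{n\to\infty}\int h_n\,d\nu_n .
\end{equation}

A \emph{test plan} on $(Y,d,\nu)$ is a probability measure $\pi$ on absolutely continuous curves $\gamma:[0,1]\to Y$ such that $\iint|\dot\gamma|^2\,dt\,d\pi<\infty$ and, for some $C$, the law of $\gamma(t)$ is at most $C\nu$ for all $t$. We call it \emph{trivial} if it is concentrated on constant curves.

\begin{prop}\label{p:lip}
\begin{enumerate}[(a)]
\item \textup{\cite{AGS}} If all test plans on $Y$ are trivial, then every $g\in L^2(\nu)$ is the $L^2$-limit of Lipschitz functions $g_k$ with $\int(\lip g_k)^2\,d\nu\to0$.
\item \textup{\cite{DGP}} Every Lipschitz function on $Y\subset Z$ has a Lipschitz extension to $Z$ for which $\lip$ is unchanged at the points of $Y$.
\end{enumerate}
\end{prop}

Part (a) is the theorem on density in energy of Lipschitz functions, in the case where the minimal weak upper gradient is zero.

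\begin{lemma}\label{l:lines}
If $(Y,d,\nu)$ has a non-trivial test plan, then some tangent of $Y$ is ruled.
\end{lemma}

\begin{proof}
Let $\pi$ be such a plan. Choose $\ell>0$ so that the curves of length at least $\ell$ have positive measure, and restrict $\pi$ to these curves. Let $\hat\gamma$ be the arclength parametrization of $\gamma$, restricted to $[0,\ell]$ and then extended to an even $2\ell$-periodic curve. Let $\Pi_0$ be the image of $\pi\otimes dt|_{[0,2\ell]}$ under $(\gamma,t)\mapsto\theta_t\hat\gamma$. This is a finite, non-zero, shift invariant measure on $\sC(Y)$. Since
\[
e_*\Pi_0(E)\le2\iint\one_E(\gamma(t))\,|\dot\gamma(t)|\,dt\,d\pi,
\]
we have $e_*\Pi_0=w\nu$ for some $w\in L^1(\nu)$.

By metric differentiability \cite{Kir}, $d(\gamma(-s),\gamma(s))/2s\to1$ as $s\downarrow0$ for $\Pi_0$-almost every $\gamma$. Put
\[
U_{j,k}=\{\gamma:\ d(\gamma(-s),\gamma(s))<2s(1-1/j)\text{ for some }s\in(0,1/k]\},
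\]
and let $w_{j,k}$ be the density of $e_*(\Pi_0|_{U_{j,k}})$. For each $j$, $w_{j,k}\downarrow0$ almost everywhere as $k\to\infty$. Fix a common Lebesgue point $y$ of all these densities such that $w(y)>0$ and $\lim_kw_{j,k}(y)=0$ for every $j$.

Choose $r_n\to0$ so that $(Y,d/r_n,\nu_n,y)$, with $\nu_n=\nu/\nu(B(y,r_n))$, converges in $Z$ to a tangent $(Y',d,\nu',o)$. Let $\Pi_n$ be the image of $\Pi_0/(w(y)\nu(B(y,r_n)))$ under $\gamma\mapsto\gamma(r_n\cdot)$. These are shift invariant measures on $\sC(Z)$, and $e_*\Pi_n=(w/w(y))\nu_n\to\nu'$ vaguely. By the Arzel\`a--Ascoli theorem, $e:\sC(Z)\to Z$ is proper. So a subsequence of $\Pi_n$ converges vaguely to a shift invariant measure $\Pi$ with $e_*\Pi=\nu'$. In particular, $\Pi$-almost every curve lies in $Y'$.

Fix positive integers $s,R,j$ and consider the open set
\[
U=\{\gamma:\ \gamma(0)\in B(o,R),\ d(\gamma(-s),\gamma(s))<2s(1-1/j)\}.
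\]
For every $k$ we eventually have $sr_n\le1/k$. Therefore $\Pi(U)\le\liminf\Pi_n(U)\le C_Rw_{j,k}(y)/w(y)$, and so $\Pi(U)=0$. Thus almost every $\gamma$ satisfies $d(\gamma(-s),\gamma(s))=2s$ for all positive integers $s$. A $1$-Lipschitz curve with this property is a line.
\end{proof}

\subsection{Existence of stable-like processes}\label{s:exist}
For $\eta>0$ and $\delta\in(0,1/2]$, we say that $\mathrm F(\eta,\delta)$ holds if every ball $B(x,r)$ has a Lipschitz cutoff $\psi$ with
\begin{equation}\label{F}
\int(L_{\delta r}\psi)^2\,d\mu\le\eta\,\frac{V(x,r)}{r^2}.
\end{equation}

\begin{lemma}\label{l:flat}
If no weak tangent of $M$ is ruled, then for every $\eta>0$ there is $\delta$ such that $\mathrm F(\eta,\delta)$ holds.
\end{lemma}

\begin{proof}
Otherwise there are $\eta>0$ and balls $B(x_n,r_n)$ with no Lipschitz cutoff satisfying \eqref{F} for $\delta=1/n$. Put $\mu_n=\mu/V(x_n,r_n)$. We may assume that $M_n=(M,d/r_n,\mu_n,x_n)$ converges to $(Y,d,\nu,o)$ in $Z$. By Lemma \ref{l:lines}, all test plans on $Y$ are trivial. Proposition \ref{p:lip} and truncation give Lipschitz functions $g_k:Z\to[0,1]$ such that $g_k\to\one_{B(o,3/2)}$ and $\lip g_k\to0$ in $L^2(\nu)$.

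Fix Lipschitz functions $a,b$ on $Z$ with
\[
\one_{B(o,1.1)}\le a\le\one_{B(o,1.2)},\qquad \one_{B(o,1.8)}\le b\le\one_{B(o,1.9)},
\]
and set $\psi_k=a+(b-a)g_k$. Then
\[
\lip\psi_k\le\lip g_k+(1-g_k)\lip a+g_k\lip b\longrightarrow0\quad\text{in }L^2(\nu).
\]
Fix $k$ with $\int(\lip\psi_k)^2\,d\nu<\eta$. For large $n$, the restriction of $\psi_k$ to $M_n$ is a cutoff for the unit ball about $x_n$. By \eqref{e:usc}, it also satisfies $\int(L_{1/n}\psi_k)^2\,d\mu_n<\eta$. This contradicts the choice of $B(x_n,r_n)$.
\end{proof}

\begin{prop}\label{p:iterate}
There are $\eta_0\in(0,1)$ and $c>0$, depending only on $C_D$, with the following property. If $\mathrm F(\eta_0,\delta)$ holds, then $M$ carries a stable-like process of every index $\beta\in(0,2+c/\log(1/\delta))$.
\end{prop}

\begin{proof}
Until \eqref{e:gain}, all constants depend only on $C_D$. Let $\psi$ satisfy \eqref{F} with $\eta\le1$. We have $L_{\delta r/2}\psi(y)\le L_{\delta r}\psi(z)$ for $z\in B(y,\delta r/2)$, and $L_{\delta r/2}\psi=0$ outside $B(x,3r)$. Averaging in $z$ and using doubling, we find a constant $p$ such that
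\begin{equation}\label{e:sup}
\sup L_{\delta r/2}\psi\le\delta^{-p}/r .
\end{equation}

Let $\lambda=\delta^q$, where the constant $q\ge4$ is chosen below. Then $4\lambda\le\delta/2$ and $\lambda\le1/16$. Fix $B(x,r)$ and put $r_k=\lambda^kr$. Let $T_k$ be the operator \eqref{e:T} for an $r_k$-net, built from the cutoffs provided by $\mathrm F(\eta_0,\delta)$. Take a $(3/r)$-Lipschitz function $f_0$ with $\one_{B(x,4r/3)}\le f_0\le\one_{B(x,5r/3)}$, and set $f_k=T_kf_{k-1}$. Since $\sum_{k\ge1}2r_k<r/3$, every $f_k$ is a Lipschitz cutoff for $B(x,r)$. Define
\[
a_k=\int(L_{4r_{k+1}}f_k)^2\,d\mu,\qquad \omega_k=\sup_{d(y,z)<3r_{k+1}}|f_k(y)-f_k(z)|.
\]
Note that $a_0\lesssim V(x,r)/r^2$.

Fix $k\ge1$, let $z_i,\psi_i,\chi_i$ be the data of $T_k$, and put $t=4r_{k+1}\le\delta r_k/2$. Since $\sum\chi_i=1$,
\begin{equation}\label{e:step}
L_tf_k(y)\le\sum_{i:\,d(z_i,y)<3r_k}|f_{k-1}(z_i)-f_{k-1}(y)|\,L_t\chi_i(y),\qquad L_t\chi_i\le\sum_{j\sim i}L_t\psi_j .
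\end{equation}
Both sums have boundedly many terms. Each difference in the first sum is at most $3r_k\inf_{B(z_i,r_k)}L_{4r_k}f_{k-1}$. Hence \eqref{F} gives
\[
a_k\lesssim\eta_0\sum_iV(z_i,r_k)\inf_{B(z_i,r_k)}(L_{4r_k}f_{k-1})^2\lesssim\eta_0\,a_{k-1}.
\]
Each such difference is also at most $\omega_{k-1}$. So \eqref{e:sup} and \eqref{e:step} give $\omega_k\lesssim\lambda\delta^{-p}\omega_{k-1}$. We now choose $\eta_0$ and $q$ so that
\[
a_k\le a_{k-1}/4,\qquad \omega_k\le\omega_{k-1}/2 .
\]
By \eqref{e:Tf}, $\|f_k-f_{k-1}\|_\infty\le\omega_{k-1}$ and $\|f_k-f_{k-1}\|_2^2\le4r_k^2a_{k-1}$. Therefore $f_k$ converges uniformly to a continuous cutoff $f$ for $B(x,r)$, and $\|f-f_k\|_2^2\lesssim r_{k+1}^24^{-k}a_0$.

We always have $K_s(g)\lesssim\|g\|_2^2$ and $K_s(g)\le s^2\int(L_sg)^2\,d\mu$. Applying these bounds to $f-f_k$ and $f_k$ respectively, we obtain
\begin{equation}\label{e:gain}
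K_s(f)\lesssim r_{k+1}^24^{-k}a_0\qquad\text{for }r_{k+2}<s\le r_{k+1},\ k\ge0.
\end{equation}
Let $\beta_0=2+\log4/(q\log(1/\delta))$, so that $\lambda^{\beta_0-2}=1/4$. With constants that may now depend on $\delta$, we get $K_s(f)\lesssim V(x,r)\min\{1,(s/r)^{\beta_0}\}$ for all $s>0$.

Let $\beta\in(0,\beta_0)$, and let $j$ be any symmetric kernel satisfying the first estimate in \eqref{e:stable}. Then
\[
\sE(f):=\iint(f(y)-f(z))^2j(y,z)\,\mu(dy)\,\mu(dz)\lesssim\sum_{n\in\mathbb Z}2^{-n\beta}K_{2^n}(f)\lesssim\frac{V(x,r)}{r^\beta}.
\]
The form $\sE$ is closed and Markovian on its maximal domain in $L^2$. The functions in $C_c(M)$ of finite energy form an algebra, stable under unit contractions, which contains a cutoff for every ball. By the Stone--Weierstrass theorem, the closure of this algebra in the form norm is the domain of a regular Dirichlet form. This form satisfies \eqref{Cap}, so Proposition \ref{p:known}(b) applies.
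\end{proof}

\subsection{Ruled tangents as an obstruction}\label{s:obs}
In this subsection $(\sE,\sF)$ satisfies $\PHI(\beta)$ with $\beta\ge2$. We equip a rescaling $M_n=(M,d/r_n,\mu_n,x_n)$, $\mu_n=c_n\mu$, with the form $\sE_n=c_nr_n^\beta\sE$ and its jumping measure $J_n$. Then \eqref{PI}--\eqref{e:KS} hold on $M_n$ with unchanged constants.

Suppose that $M_n\to(Y,d,\nu,o)$ in $Z$. By \eqref{J}, after passing to a subsequence, $J_n$ converges vaguely on $Z\times Z\setminus\diag$ to a measure $J_Y$ concentrated on $Y\times Y$. Applying \eqref{J} on a neighborhood of $D(x,r,\delta r)$, we see that
\begin{equation}\label{e:JY}
J_Y\le\frac{C_\delta}{r^\beta\nu(B(x,r))}\,\nu\otimes\nu\quad\text{on }D(x,r,\delta r),\qquad x\in Y,\ r>0,\ \delta\in(0,1).
\end{equation}
We first transfer the cutoffs in \eqref{Cap} to $Y$.

\begin{lemma}\label{l:limit}
For every ball $B=B(x,\rho)$ in $Y$ there is a Borel function $f:Y\to[0,1]$, vanishing outside $B(x,3\rho)$, such that
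\begin{equation}\label{e:f}
\int f\,d\nu\ge\nu(B),\qquad\int(f(y)-f(z))^2\,J_Y(dy,dz)<\infty .
\end{equation}
Moreover, $f$ is the $L^2(\nu)$-limit of Lipschitz functions $g_j$ on $Y$ with
\begin{equation}\label{e:g}
\int(\lip g_j)^2\,d\nu\lesssim2^{-j(\beta-2)}\,\nu(B)/\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose $y_n\in M_n$ with $y_n\to x$, and let $f_n$ be the cutoff for $B(y_n,\rho)$ given by \eqref{Cap}. For $j\ge1$ and $s=2^{-j}\rho$, put
\[
g_{n,j}(y)=\frac{\int(s-d(y,z))_+f_n(z)\,\mu_n(dz)}{\int(s-d(y,z))_+\,\mu_n(dz)},\qquad y\in M_n .
\]
By doubling, $sL_sg_{n,j}(y)$ is at most a constant times the mean of $|f_n-f_n(y)|$ over $B(y,2s)$. So is $|g_{n,j}(y)-f_n(y)|$. Thus $g_{n,j}$ is $(C/s)$-Lipschitz, and by \eqref{e:KS},
\begin{equation}\label{e:smooth}
\int(f_n-g_{n,j})^2\,d\mu_n+s^2\int(L_sg_{n,j})^2\,d\mu_n\lesssim K_{2s}(f_n)\lesssim2^{-j\beta}\mu_n(B(y_n,\rho)).
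\end{equation}

Extend the $g_{n,j}$ to $[0,1]$-valued functions on $Z$, supported in a fixed compact set, with Lipschitz constants bounded independently of $n$. Along a subsequence, $g_{n,j}\to g_j$ uniformly for every $j$. The restriction of $g_j$ to $Y$ vanishes outside $B(x,3\rho)$, and it satisfies \eqref{e:g} by \eqref{e:fatou} and \eqref{e:smooth}. We also have
\begin{equation}\label{e:close}
\lim_{j\to\infty}\limsup_{n\to\infty}\|f_n-g_j\|_{L^2(\mu_n)}=0 .
\end{equation}
Hence $(g_j)$ is Cauchy in $L^2(\nu)$. Its limit $f$ satisfies $\int f\,d\nu\ge\liminf\int f_n\,d\mu_n\ge\nu(B)$.

Write $\Delta g(y,z)=g(y)-g(z)$, and let $h\in C_c(Z\times Z\setminus\diag)$ with $0\le h\le1$. By \eqref{J}, $hJ_n\le C_h\,\mu_n\otimes\mu_n$, and so $hJ_Y\le C_h\,\nu\otimes\nu$. Consequently,
\[
\|\Delta g_j\|_{L^2(hJ_Y)}=\lim_n\|\Delta g_j\|_{L^2(hJ_n)}\le\sup_n\sE_n(f_n)^{1/2}+C_h'\limsup_n\|f_n-g_j\|_{L^2(\mu_n)} .
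\]
Let $j\to\infty$, using \eqref{e:close}, and then let $h\uparrow1$. This proves the second part of \eqref{e:f}.
\end{proof}

Suppose now that $Y$ is ruled by $\Pi$, and put $F=f\circ e$. Along any line, $|g_j(\gamma(t))-g_j(\gamma(0))|\le\int_0^t\lip g_j(\gamma(u))\,du$. By shift invariance and \eqref{e:g},
\begin{equation}\label{e:orbit}
\|F\circ\theta_t-F\|_{L^2(\Pi)}^2\lesssim t^2\,\frac{\nu(B)}{\rho^2}\,\lim_{j\to\infty}2^{-j(\beta-2)},\qquad t>0.
\end{equation}
On the other hand, $\gamma(0)$ and $\gamma(6\rho)$ cannot both lie in $B(x,3\rho)$. Hence
\begin{equation}\label{e:move}
\|F\circ\theta_{6\rho}-F\|_{L^1(\Pi)}=2\int f\,d\nu\ge2\nu(B).
\end{equation}
These two estimates are the starting point of the main step.

\begin{prop}\label{p:vanish}
If $Y$ is ruled, then $\beta=2$, and for $\nu$-almost every $y\in Y$,
\begin{equation}\label{e:vanish}
\lim_{r\downarrow0}\frac{r^2J_Y(D(y,r,\delta r))}{\nu(B(y,r))}=0\qquad\text{for all }\delta\in(0,1).
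\end{equation}
\end{prop}

\begin{proof}
If $\beta>2$, then \eqref{e:orbit} contradicts \eqref{e:move}. So $\beta=2$. Fix a ball $B=B(x,\rho)$, and let $f$ and $F$ be as above.

\emph{Step 1: the derivative along lines.} By \eqref{e:orbit}, $t\mapsto F\circ\theta_t$ is a Lipschitz curve in the Hilbert space $L^2(\Pi)$. It is differentiable at some $t$, and hence at every $t$ by the group property. So there is $\xi\in L^2(\Pi)$ with $\|\xi\|_2^2\lesssim\nu(B)/\rho^2$ such that, for each $t>0$,
\begin{equation}\label{e:xi}
F\circ\theta_t-F=\int_0^t\xi\circ\theta_u\,du\qquad\Pi\text{-a.e.}
\end{equation}
The function $\xi$ vanishes outside $e^{-1}(B(x,4\rho))$. By \eqref{e:move}, $\|\xi\|_1\ge\nu(B)/(3\rho)$. Therefore
\[
\Pi(\xi\ne0)\ge\|\xi\|_1^2/\|\xi\|_2^2\gtrsim\nu(B).
\]
By the Lebesgue differentiation theorem on $\bR$, Fubini's theorem and shift invariance, $t^{-1}\int_0^t\xi\circ\theta_u\,du\to\xi$ almost everywhere as $t\downarrow0$. So, up to a null set, $\{\xi\ne0\}$ is the increasing union of the sets
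\[
G_k=\Big\{\gamma:\ \Big|\int_0^t\xi(\theta_u\gamma)\,du\Big|\ge\frac tk\ \text{ for all }t\in(0,1/k]\Big\}.
\]
Write $e_*(\Pi|_{G_k})=w_k\nu$, where $0\le w_k\le1$, and put $E_k=\{w_k\ge1/k\}$. Up to a null set, $E=\bigcup_kE_k$ lies in $B(x,4\rho)$, and
\begin{equation}\label{e:E}
\nu(E)\ge\Pi(\xi\ne0)\gtrsim\nu(B).
\end{equation}

\emph{Step 2: the values of $f$ are spread out.} Fix integers $k,n\ge1$, a point $y\in Y$, a radius $r\le1/k$, and an interval $I$ of length less than $r/(kn)$. Let
\[
H=\{\gamma\in G_k:\ \gamma(0)\in\ol B(y,r),\ F(\gamma)\in I\}.
\]
By \eqref{e:xi} and the definition of $G_k$, the sets $\theta_{ir/n}H$, $0\le i<n$, are pairwise disjoint up to null sets. They have equal measure and lie in $e^{-1}(B(y,2r))$. Hence
\[
\nu\big(E_k\cap\ol B(y,r)\cap f^{-1}(I)\big)\le k\,\Pi(H)\le\frac kn\,\nu(B(y,2r)).
\]
Put $\kappa=1/(3kn)$ and apply this with $I=[f(z)-\kappa r,f(z)+\kappa r]$ for each $z\in\ol B(y,r)$. If $y$ is a density point of $E_k$, we obtain
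\begin{equation}\label{e:spread}
\limsup_{r\downarrow0}\frac{\nu\otimes\nu\{(z,z')\in\ol B(y,r)^2:\ |f(z)-f(z')|\le\kappa r\}}{\nu(B(y,r))^2}\le\frac{C_D^2k}n .
\end{equation}

\emph{Step 3: the jumps disappear.} By \eqref{e:JY} and \eqref{e:f}, the first marginal of $\one_{\{d\le1/i\}}(\Delta f)^2J_Y$ has a density $h_i\in L^1(\nu)$, and $h_i\downarrow0$ almost everywhere. The Lebesgue differentiation theorem, applied to each $h_i$, shows that
\[
u(y,r):=\frac1{\nu(B(y,r))}\int_{\ol B(y,r)^2}(\Delta f)^2\,dJ_Y\longrightarrow0\quad\text{as }r\downarrow0
\]
for almost every $y$. Let such a $y$ be a density point of $E_k$. Split $D(y,r,\delta r)$ according to whether $|\Delta f|\le\kappa r$. On the first part use \eqref{e:JY} and \eqref{e:spread}, and on the second use Chebyshev's inequality. This gives
\[
\limsup_{r\downarrow0}\frac{r^2J_Y(D(y,r,\delta r))}{\nu(B(y,r))}\le\frac{C_\delta C_D^2k}n+\kappa^{-2}\lim_{r\downarrow0}u(y,r)=\frac{C_\delta C_D^2k}n .
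\]
As $n$ is arbitrary, \eqref{e:vanish} holds at almost every point of $E$.

By \eqref{e:E}, the set where \eqref{e:vanish} holds occupies a fixed proportion of every ball. Its complement has no density points, and is therefore null.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Lemma \ref{l:flat} and Proposition \ref{p:iterate} give (iv)$\Rightarrow$(iii). Clearly (iii) implies (i) and (ii), and Proposition \ref{p:vanish} gives (i)$\Rightarrow$(iv).

Assume (ii), so that $\PHI(2)$ holds. By \eqref{VD}, there is $\delta\in(0,1)$ with $V(y,\delta r)\le V(x,r)/2$ for all $y\in B(x,r)$. The lower bound on $j$ in \eqref{e:stable} then yields $J(D(x,r,\delta r))\gtrsim V(x,r)/r^2$. On any weak tangent $Y$, it follows that $J_Y(D(y,2r,\delta r))\gtrsim\nu(B(y,r))/r^2$ for all $y$ and $r$. So \eqref{e:vanish} fails everywhere, and $Y$ is not ruled.
\end{proof}

To prove Theorem \ref{t:two}, we show that \eqref{PI} becomes the usual Poincar\'e inequality once the jumps have disappeared.

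\begin{lemma}\label{l:PI}
\begin{enumerate}[(a)]
\item If $\PHI(2)$ holds, there is $A'\ge1$ such that, for all compactly supported Lipschitz $f:M\to[0,1]$, all $B=B(x,R)$ and all $s\in(0,R]$,
\begin{equation}\label{e:P}
\int_B|f-f_B|^2\,d\mu\lesssim R^2\Big(\int_{B(x,A'R)}(L_{5s}f)^2\,d\mu+J(D(x,A'R,s))\Big).
\end{equation}
\item Let $(Y_n,d,\nu_n,o_n)\to(Y',d,\nu',o)$. Suppose that \eqref{e:P} holds on $Y_n$ with uniform constants and with measures $J_n$ such that $J_n(D(o_n,m,1/m))\to0$ for every $m\ge 1$. Then $Y'$ is a PI space.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $g=Tf$, where \eqref{e:T} is formed with an $s$-net and the cutoffs from \eqref{Cap}. The bounded functions in $\sF$ form an algebra. Hence $g\in\sF$, $0\le g\le1$ and $\sE(\chi_i)\lesssim V(z_i,s)/s^2$. On $B(z_k,2s)$, the function $g$ differs by a constant from
\[
g_k=\sum_{i\sim k}(f(z_i)-f(z_k))\chi_i,\qquad\text{and}\qquad\sE(g_k)\lesssim\int_{B(z_k,s)}(L_{5s}f)^2\,d\mu .
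\]
So $\sE(g_k)$ bounds both $\Gamma_c(g)(B(z_k,s))$ and the contribution to $\sE(g)$ of the jumps of length less than $s$ starting in $B(z_k,s)$. Sum over those $k$ for which $B(z_k,s)$ meets $B(x,AR)$. The remaining jumps within $B(x,AR)$ contribute at most $J(D(x,AR,s))$. Now \eqref{PI} for $g$, together with \eqref{e:Tf}, gives \eqref{e:P} with $A'=A+2$.

(b) Fix a ball $B=B(x,R)$ and a Lipschitz function $f$ on $Y'$. The desired inequality is local and invariant under affine changes of $f$. By Proposition \ref{p:lip}(b), we may thus assume that $f$ is a compactly supported Lipschitz function from $Z$ to $[0,1]$, and compute $\lip f$ in $Z$. Apply \eqref{e:P} to the balls $B(y_n,2R)$, where $Y_n\ni y_n\to x$. Let $n\to\infty$ and then $s\downarrow0$. The jump term vanishes in the first limit, and \eqref{e:usc} gives
\[
\int_B|f-f_B|^2\,d\nu'\lesssim R^2\int_{\ol B(x,3A'R)}(\lip f)^2\,d\nu'.\qedhere
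\]
\end{proof}

With $J_n=0$, part (b) includes the known fact \cite{Chee} that weak tangents of PI spaces are PI spaces.

\begin{proof}[Proof of Theorem \ref{t:two}]
Let $M_n\to Y$ and $J_n\to J_Y$ as above, and let $y$ satisfy \eqref{e:vanish}. Let $Y'$ be the limit of $Y_k=(Y,d/t_k,b_k\nu,y)$, where $t_k\to0$. Then $b_k\asymp1/\nu(B(y,t_k))$. By \eqref{e:vanish} and doubling, there are $m_k\to\infty$ such that
\[
b_kt_k^2\,J_Y(D(y,2m_kt_k,t_k/m_k))\to0 .
\]
Take $y_n\in M_n$ with $y_n\to y$. For fixed $k$, the rescalings of $M_n$ with parameters $y_n,t_k,b_k$ converge to $Y_k$, and
\[
\limsup_{n\to\infty}J_n(D(y_n,m_kt_k,t_k/m_k))\le J_Y(D(y,2m_kt_k,t_k/m_k)).
\]
A diagonal sequence therefore consists of rescalings of $M$ that converge to $Y'$ and satisfy the hypotheses of Lemma \ref{l:PI}(b). So $Y'$ is a PI space. The last assertion of the theorem follows from the first and Theorem \ref{t:main}.
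\end{proof}

\subsection{Measures on Euclidean space}\label{s:euc}
In this subsection, balls are taken in $\bR^N$. Up to isometry, the weak tangents of a measure that is doubling on its support are its blow-ups. A blow-up of a blow-up is again a blow-up. We say that a measure \emph{splits} if it is invariant under the translations along some line. The following blow-up argument is standard in geometric measure theory.

\begin{lemma}\label{l:split}
Let $\nu$ be a measure on $\bR^N$ that is doubling on its support. Suppose that $\nu$ is ruled, or that $\dv(b\nu)=0$ for a bounded vector field $b$ that is not $\nu$-almost everywhere zero. Then some blow-up of $\nu$ splits.
\end{lemma}

\begin{proof}
Suppose that $\nu$ is ruled by $\Pi$. Each line has a constant unit velocity $\dot\gamma$. Choose $u\in\bR^N$ so that $G=\{\dot\gamma\cdot u>0\}$ has positive measure, and define $b$ by $b\nu=e_*(\one_G\,\dot\gamma\,\Pi)$. Then $|b|\le1$ and $b\cdot u$ is not almost everywhere zero. For $\psi\in C_c^\infty(\bR^N)$, the integral $\int_G\psi(\gamma(t))\,d\Pi$ does not depend on $t$. Differentiating gives $\dv(b\nu)=0$. So it suffices to treat the second case.

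Let $y$ be a Lebesgue point of $b$ with $b(y)\ne0$, and let $\nu'$ be a tangent at $y$. Passing to the limit gives $\dv(b(y)\nu')=0$. Thus $\nu'$ is invariant in the direction $b(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:euclid}]
(a) A measure that splits is ruled. By Lemma \ref{l:split}, (iv) therefore fails if and only if some blow-up of $\mu$ splits. After rescaling to the unit ball, the gradients of the test functions defining $\eps(\mu)$ form a precompact set in the uniform norm. Hence a blow-up that splits forces $\eps(\mu)=0$. Conversely, if $\eps(\mu)=0$, then a minimizing sequence produces a blow-up $\nu$ and a unit vector $v$ with $\partial_v\nu=0$ in $B(0,1)$. Any tangent of $\nu$ at $0$ splits.

(b) In this part, constants depend only on $C_D$. Put $\eps=\eps(\mu)/2$. For $z\in M$, $\sigma>0$ and $v\in\bR^N$, there is $\psi\in C_c^\infty(B(z,\sigma))$ with
\begin{equation}\label{e:test}
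|\nabla\psi|\le|v|,\qquad|\nabla^2\psi|\le|v|/\sigma,\qquad\int v\cdot\nabla\psi\,d\mu\ge\eps|v|^2V(z,\sigma).
\end{equation}
For $f\in C_c^\infty(\bR^N)$, define
\[
Q(f)=\int|\nabla f|^2\,d\mu,\qquad H_s(f)=s^2\int\sup_{B(y,s)}|\nabla^2f|^2\,\mu(dy),\qquad\Phi_s=Q+H_s .
\]
Then $\int(L_sf)^2\,d\mu\le2\Phi_s(f)$.

Given $f$ and $s$, let $\sigma=\lambda s$, where $\lambda\le1/2$ is chosen below. Take a $\sigma$-net $\{z_i\}$ of $M$, and let $\psi_i$ satisfy \eqref{e:test} with $z=z_i$ and $v=v_i:=\nabla f(z_i)$. Put
\[
g=\sum_i\psi_i,\qquad S=\sum_i|v_i|^2V(z_i,\sigma),\qquad H=H_s(f).
\]
By bounded overlap, $\sum_i\int_{B(z_i,\sigma)}|\nabla f-v_i|^2\,d\mu\le C\lambda^2H$. It follows that
\[
Q(f)\le2S+C\lambda^2H,\qquad\int\nabla f\cdot\nabla g\,d\mu\ge\eps S-C\lambda\sqrt{HS}.
\]
Also $\Phi_\sigma(g)\le CS$ and $H_\sigma(f)\le\lambda^2H$. Hence there is $C'\ge1$ such that, for all $t>0$,
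\[
\Phi_\sigma(f-tg)\le Q(f)-2t\eps S+C't^2S+C'\lambda^2H .
\]
Take $t=\eps/C'$. The right-hand side is then at most $(1-\eps^2/2C')Q(f)+C''\lambda^2H$. Choosing $\lambda$ with $C''\lambda^2\le1/2$, we obtain
\begin{equation}\label{e:contract}
\Phi_{\lambda s}(f-tg)\le\Big(1-\frac{\eps^2}{2C'}\Big)\Phi_s(f).
\end{equation}

Given $B(x,r)$, start with $s=r/6$ and a smooth radial function $f_0$ satisfying $\one_{B(x,4r/3)}\le f_0\le\one_{B(x,5r/3)}$ and $\Phi_{r/6}(f_0)\lesssim V(x,r)/r^2$. Iterate \eqref{e:contract}. The $k$th step changes the function only within distance $\lambda^kr/6$ of the support of its gradient. So each iterate, truncated to $[0,1]$, is a cutoff for $B(x,r)$. After $k\lesssim\eps^{-2}$ steps we obtain $\mathrm F(\eta_0,\delta)$ with $\delta=\lambda^k/6$. Proposition \ref{p:iterate} completes the proof.

(c) By (a) and Theorem \ref{t:two}, some blow-up of $\mu$ is a PI space. That such a measure has flat blow-ups is known from the theory of differentiation \cite{Chee,DMR}; we give a short proof from the lemmas above.

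Among the PI blow-ups of $\mu$, choose one, $\nu$, that is invariant under a subspace $W$ of maximal dimension. Then $\nu$ is the product of Lebesgue measure on $W$ and a doubling measure $\nu_0$ on $W^\perp$. Testing with $W$-invariant functions shows that $\nu_0$ is also a PI space.

Suppose that $\nu_0$ is not a point mass. Then it has a non-trivial test plan, since otherwise Proposition \ref{p:lip}(a) and the Poincar\'e inequality would make every function in $L^2(\nu_0)$ constant. By Lemmas \ref{l:lines} and \ref{l:split}, some blow-up of $\nu_0$ splits. Its product with Lebesgue measure on $W$ is a blow-up of $\nu$, hence a PI space, and it is invariant under a larger subspace. This contradiction shows that $\nu_0$ is a point mass.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dset}]
The support of a blow-up is a local Hausdorff limit of rescalings of $M$. So \eqref{NC} prevents any blow-up from splitting.

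Suppose that \eqref{NC} fails at $(x_n,r_n,v_n)$ with $c=n^{-2}$. Rescale at $x_n$ by $r_n/n$. A subsequence converges to a blow-up $\nu$ whose support $Y$ satisfies $Y+\bR v=Y$, where $v=\lim v_n$. Since $\nu$ is Ahlfors $\alpha$-regular, the Hausdorff measure $\mathcal H^\alpha|_Y$ equals $w\nu$ with $w\asymp1$. This measure is invariant in the direction $v$, so $\dv(wv\,\nu)=0$. By Lemma \ref{l:split}, some blow-up of $\mu$ splits. Theorem \ref{t:euclid}(a) now gives the equivalence.

Finally, all blow-ups of $\mu$ are $\alpha$-regular. So the last assertion follows from Theorem \ref{t:euclid}(c).
\end{proof}

\begin{example}\label{x:sharp}
Let $a\in(0,1/4]$, and let $m$ be the self-similar probability measure on $[-\frac12,\frac12]$ that gives the weights $\frac{1+a}3,\frac{1-2a}3,\frac{1+a}3$ to the three thirds. Extend it to a measure $\mu$ on $\bR$ by $\mu(3E)=\frac3{1-2a}\mu(E)$. Adjacent triadic intervals of equal length have comparable measure, so \eqref{VD} holds uniformly in $a$.

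For $k=1,2$,
\[
\int\cos(2\pi ky)\,m(dy)=\prod_{n\ge1}\Big(\frac{1-2a}3+\frac{2(1+a)}3\cos\frac{2\pi k}{3^n}\Big)\le-ca,
\]
because the first factor is $-a$ and the product of the others is bounded below by a positive constant. The function $h(y)=\cos2\pi y+\cos4\pi y$ vanishes at $\pm\frac12$ and has mean zero on $[-\frac12,\frac12]$. So its primitive is a $C^{1,1}$ function supported in this interval. Rescaling it to a triadic interval of length comparable to $r$ inside $B(x,r)$, and mollifying, we get $\eps(\mu)\gtrsim a$.

Now let $\beta\in\sB(\bR,\mu)$ with $\beta\ge2$, and let $f$ be the cutoff for $B(0,1/4)$ given by \eqref{Cap}. Let $I_1,\dots,I_{l+1}$ be the consecutive triadic intervals of length $3^{-n}$, from the one containing $0$ to the first one beyond $1/2$. By the Cauchy--Schwarz inequality and \eqref{e:KS},
\[
1\le\Big(\sum_{i\le l}|f_{I_i}-f_{I_{i+1}}|\Big)^2\lesssim K_{3^{1-n}}(f)\sum_{i\le l}\frac1{\mu(I_i)}\lesssim3^{-n\beta}\Big(\frac6{1+a}+\frac3{1-2a}\Big)^n .
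\]
The last bracket is $9+O(a^2)$. Letting $n\to\infty$ gives $\beta\le2+Ca^2$. Together with Theorem \ref{t:euclid}(b), this shows that $\sup\sB(\bR,\mu)-2\asymp\eps(\mu)^2\asymp a^2$.
\end{example}

\end{document}
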